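# What TQFTs Detect about Simply Connected Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Katherine Novey has shown that in every dimension $n\geq 6$ there are simply connected closed manifolds of different homotopy types on which all ordinary TQFTs agree. We determine the exact extent of this failure, in even and odd dimensions and without assuming that the TQFTs are ordinary. Two simply connected closed topological manifolds of dimension $n\ge 6$ are indistinguishable by complex TQFTs if and only if their profinite completions are equivalent, compatibly with their normal bundles and fundamental bordism classes. The same holds for smooth manifolds, up to connected sum with the Kervaire sphere when $n\equiv 1 \pmod 4$. We deduce that TQFTs determine such a manifold up to finitely many possibilities, but do not determine even its real cohomology ring.

## 1 Introduction

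Throughout, manifolds are compact and oriented. They are either all smooth or all topological, and "$\cong$" denotes orientation-preserving isomorphism in the chosen category.

An $n$-dimensional **TQFT** is a symmetric monoidal functor $\mathcal Z:\mathrm{Bord}_n\to\mathrm{Vect}_{\mathbb C}$. As in [No], it is **ordinary** if the algebra $\mathcal Z(S^{j-1}\times K)$ is semisimple for all $j$ and all closed $(n-j)$-manifolds $K$. We call two closed manifolds **indistinguishable** if every TQFT, ordinary or not, takes the same value on them.

Novey [No] exhibits pairs of simply connected manifolds, in all dimensions $n\geq6$, which are not homotopy equivalent and which ordinary TQFTs cannot tell apart. Our aim is to find all such pairs.

Write $\mathbf B$ for $\mathrm{BSO}$ or $\mathrm{BSTOP}$, according to the category. The stable normal bundle makes a closed $n$-manifold $M$ a space over $\mathbf B$, and the identity of $M$ represents a class $[M]$ in the normal bordism group $\Omega_n(M)$. Hats denote profinite completion. A map $\widehat M\to\widehat N$ over $\widehat{\mathbf B}$ induces a map on $\Omega_n\otimes\widehat{\mathbb Z}$ (see Section 3.2).

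**Definition 1.1.** Simply connected closed $n$-manifolds $M$ and $N$ have the **same genus** if there is a homotopy equivalence $\widehat M\to\widehat N$ over $\widehat{\mathbf B}$ that carries $[M]$ to $[N]$.

Without the hats, this is the Browder–Novikov criterion for $M$ and $N$ to be isomorphic up to connected sum with an element of $bP_{n+1}$, the group of homotopy spheres bounding parallelizable manifolds. Completed manifold structures go back to Sullivan [Su]; see also [Hu].

**Theorem A.** *Let $M$ and $N$ be simply connected closed manifolds of dimension $n\geq6$. Unless the category is smooth and $n\equiv1\pmod 4$, the following are equivalent.*

1. *$M$ and $N$ are indistinguishable.*
2. *No ordinary TQFT distinguishes $M$ and $N$.*
3. *$M$ and $N$ have the same genus.*

*In the remaining case, (1) implies (2) and (2) implies (3). Moreover, (3) holds if and only if $M$ is indistinguishable from $N$ or from $N\#\Sigma_K$, where $\Sigma_K$ is the Kervaire sphere.*

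Since $\Sigma_K$ is a homotopy sphere, the answer for homotopy types has no exceptions. The homotopy types that TQFTs confuse with $M$ are exactly those of the manifolds in the genus of $M$.

### 1.1 Summary of Previous Results

Kreck and Teichner [KT] proved that TQFTs distinguish all simply connected closed smooth $5$-manifolds. In even dimensions, Reutter [Re] and Reutter and Schommer-Pries [RS] proved that semisimple TQFTs are invariants of stable diffeomorphism. A converse is given in [RS] for $2q$-manifolds with $\pi$-finite tangential $(q-1)$-type. For $q\geq 3$, this hypothesis excludes every manifold with infinite $\pi_2$.

Novey showed that the hypothesis cannot be dropped. Her examples are the products of a sphere with the topological $4$-manifolds whose intersection forms are $E_8\oplus E_8$ and $E_{16}$. The proof is by dimensional reduction, so it needs both a product decomposition and an ordinary TQFT.

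The idea that TQFTs see only profinite information appears in Funar's work on torus bundles [Fu]. It also underlies the following theorem of Gripaios and Randal-Williams, which we will use.

**Theorem 1.2** ([GR, Theorem 1])**.** *If $n\equiv3\pmod4$ and $\Sigma\in bP_{n+1}$, then $\mathcal Z(M\#\Sigma)=\mathcal Z(M)$ for every smooth $n$-dimensional TQFT $\mathcal Z$ and every nonempty bordism $M$.*

### 1.2 Summary of Results and Organization of the Paper

In Section 2, we show that every TQFT of dimension $n\geq6$ allows a connected summand $S^j\times S^{n-j}$, $2\le j\le n-2$, to be cancelled. This replaces the assumption that the TQFT is ordinary. Section 3 collects background.

Section 4 shows that each TQFT has a modulus $m$ such that, below the middle dimension, it cannot tell surgery on an $m$-fold multiple of a sphere from a trivial surgery. Section 5 is purely topological. It shows that, for every $m$, such surgeries make two manifolds of the same genus isomorphic up to $bP_{n+1}$. Section 6 uses the gauge theories of [RS] to prove the converse and completes the proof of Theorem A.

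Section 7 contains two applications.

**Theorem B.** *A simply connected closed manifold of dimension $n\geq6$ is indistinguishable from only finitely many simply connected closed manifolds, up to isomorphism.*

**Theorem C.** *In every dimension $n\geq6$ there are indistinguishable simply connected closed smooth manifolds with non-isomorphic real cohomology rings. There are also arbitrarily large families of such manifolds that are pairwise indistinguishable and pairwise not homotopy equivalent. For $n=2q$, these differences persist after connected sums with copies of $S^q\times S^q$.*

We do not decide when $N$ and $N\#\Sigma_K$ are distinguishable. Nor do we treat manifolds that are not simply connected, such as the $5$-dimensional examples of [No].

## 2 Products of Spheres are Invertible

Let $\mathcal Z$ be an $n$-dimensional TQFT, $n\ge2$. Then $\mathcal Z(S^{n-1})$ is a finite-dimensional commutative algebra with a counit $\varepsilon$. For a connected closed $n$-manifold $M$, put $\langle M\rangle=\mathcal Z(M\setminus\operatorname{Int}D^n)\in\mathcal Z(S^{n-1})$. The axioms give
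$$\langle M\#N\rangle=\langle M\rangle\langle N\rangle,\qquad \mathcal Z(M)=\varepsilon\langle M\rangle,\qquad \operatorname{tr}\langle M\rangle=\mathcal Z\big(M\#(S^1\times S^{n-1})\big),$$
where $\operatorname{tr}$ is the trace of multiplication. They also give $\dim\mathcal Z(Y)=\mathcal Z(Y\times S^1)$. We write $s_j=\langle S^j\times S^{n-j}\rangle$.

**Theorem 2.1.** *For every TQFT of dimension $n\geq6$, the elements $s_2,\dots,s_{n-2}$ are invertible.*

The proof sets an exponential bound on dimensions against a superexponential supply of independent vectors. This strategy is borrowed from the theory of tensor categories of moderate growth [De, EP].

A topological TQFT restricts to a smooth one, so we work smoothly. For the next three lemmas, $\mathcal Z$ is $6$-dimensional, $\mathcal W=\mathcal Z(-\times S^1)$, and angle brackets refer to $\mathcal W$.

Simply connected closed spin $5$-manifolds are determined up to oriented diffeomorphism by $H_2$ [Sm, Ba]. For a square integer matrix $a$, let $Y_a$ be the one with $H_2=\operatorname{coker}a\oplus\operatorname{coker}a$; it is constructed in the next proof. For an algebra homomorphism $\chi:\mathcal W(S^4)\to\mathbb C$, set
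$$\varphi_\chi(a)=\chi\langle Y_a\rangle .$$
This function depends only on $\operatorname{coker}a$, is multiplicative under block sums, and equals $1$ on unimodular matrices. We view integers as $1\times1$ matrices, so $Y_0=\#^2(S^2\times S^3)$.

**Lemma 2.2.** *There is a constant $C$ such that, for all $r$, the translates of $\varphi_\chi$ on the additive group $M_r(\mathbb Z)$ span a space $\mathcal E_r$ of dimension at most $C^r$.*

*Proof.* Let $U=\natural^{2r}(S^2\times D^3)$, so that $\partial U=\#^{2r}(S^2\times S^2)$. Write $H_2(\partial U)=\mathbb Z^{2r}\oplus\mathbb Z^{2r}$ in a hyperbolic basis whose first half spans the kernel of the map to $H_2(U)$. For $a\in M_r(\mathbb Z)$, the map
$$(x,y)\mapsto(x,\,y+S_ax),\qquad S_a=\begin{pmatrix}0&a\\-a^T&0\end{pmatrix},$$
is an isometry. Every isometry of $H_2(\partial U)$ is induced by a diffeomorphism [W1]; choose one, $g_a$, inducing this map.

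Glue two copies of $U$ by $g_ag_{a'}$. The result is simply connected and has $H_2=\operatorname{coker}S_{a+a'}$. It is spin, because its $H_2$ is carried by the spin hypersurface $\partial U$. So it is $Y_{a+a'}$.

Hence $\varphi_\chi(a+a')=\ell_a(w_{a'})$ for a vector $w_{a'}\in\mathcal W(\partial U)$ and a functional $\ell_a$. Therefore
$$\dim\mathcal E_r\leq\dim\mathcal W(\partial U)=\mathcal Z(\partial U\times S^1\times S^1).$$
The right side is $\varepsilon(s_2^{2r})$, computed in the $4$-dimensional theory $\mathcal Z(-\times S^1\times S^1)$. This grows at most exponentially. ∎

**Lemma 2.3.** *For all $\chi$ and $r$, the function $\varphi_\chi$ takes finitely many values on $M_r(\mathbb Z)$.*

*Proof.* By Smith normal form, it is enough to treat $r=1$.

First suppose $\varphi_\chi(0)\neq0$. Consider
$$f_x(y)=\varphi_\chi\begin{pmatrix}x&y\\0&0\end{pmatrix}=\varphi_\chi(\gcd(x,y))\,\varphi_\chi(0).$$
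By Lemma 2.2, the functions $f_x$ with $x\ne0$ span a finite-dimensional space. Each is periodic, so they have a common period $m\geq1$. The equation $f_x(0)=f_x(m)$ gives $\varphi_\chi(x)=\varphi_\chi(\gcd(x,m))$ for $x\neq 0$. This proves the lemma for such $\chi$.

Now we treat all $\chi$. For a connected closed $5$-manifold $Y$, a cancelling pair of $2$- and $3$-handles in $Y\times I$ makes $\mathcal Z(Y)$ a retract of $\mathcal Z(Y\#(S^2\times S^3))$. Also, $\operatorname{tr}\langle Y\rangle=\dim\mathcal Z(Y\#(S^1\times S^4))$ is a nonnegative integer. Thus, for $j\geq1$,
$$0\leq\operatorname{tr}\big(\langle Y_x\rangle^j\big)\leq\operatorname{tr}\big(\langle Y_x\rangle^j\langle Y_0\rangle\big)=\sum_\chi d_\chi\,\varphi_\chi(x)^j\varphi_\chi(0),$$
where $d_\chi$ is the dimension of the local factor of $\mathcal W(S^4)$ at $\chi$. Only those $\chi$ with $\varphi_\chi(0)\neq0$ contribute, so the right side is bounded in $x$. Hence each $\operatorname{tr}(\langle Y_x\rangle^j)$ takes finitely many values as $x$ varies. By Newton's identities, so does the characteristic polynomial of $\langle Y_x\rangle$. Its roots are the numbers $\varphi_\chi(x)$. ∎

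**Lemma 2.4.** *The element $\langle S^2\times S^3\rangle$ is invertible in $\mathcal W(S^4)$.*

*Proof.* Otherwise $\varphi=\varphi_\chi$ satisfies $\varphi(0)=0$ for some $\chi$. It then vanishes on all singular matrices.

By Lemmas 2.2 and 2.3, $\varphi$ has only finitely many translates on $M_r(\mathbb Z)$. So it descends to $M_r(\mathbb Z/m)$ for some $m$. The set $\Xi$ of characters in its Fourier expansion is a basis of $\mathcal E_r$. For $g\in GL_r(\mathbb Z)$ we have $\varphi(ga)=\varphi(a)$, so $\Xi$ is preserved by $\xi\mapsto\xi^g$, where $\xi^g(a)=\xi(ga)$.

Let $e_{ij}$ be the matrix units. For a function $f$ on $M_r(\mathbb Z/m)$, put
$$\Lambda(f)=\sum_{J\subset\{1,\dots,r\}}(-1)^{r-|J|}\operatorname*{avg}_u f\Big(u+\sum_{j\in J}e_{jj}\Big),$$
where $u$ ranges over strictly upper triangular matrices. Then $\Lambda(\varphi)=1$, so $\Lambda(\xi)\neq0$ for some $\xi\in\Xi$. This forces
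$$\xi(e_{ij})=1\ \text{ for } i<j,\qquad \xi(e_{jj})\neq1\ \text{ for all } j.$$

Let $g$ be lower unitriangular with entries in $\{0,1\}$. For $i<j$,
$$\xi^g(e_{ij})=\xi(e_{jj})^{g_{ji}}\prod_{l>j}\xi(e_{lj})^{g_{li}}.$$
By descending induction on $j$, the character $\xi^g$ determines every $g_{ji}$. Hence $\dim\mathcal E_r\geq2^{r(r-1)/2}$, contradicting Lemma 2.2 for large $r$. ∎

*Proof of Theorem 2.1.* Let $\mathcal Z$ be $n$-dimensional. The complement of the standard $D^{n-1}\times S^1\subset D^n$ gives a map $\mathcal Z(S^{n-2}\times S^1)\to\mathcal Z(S^{n-1})$. This is a unital algebra homomorphism, since two parallel copies of the core circle form a standard framed unlink.

Its source is the sphere algebra of $\mathcal Z(-\times S^1)$. It sends $\langle Y\rangle$ to $\langle\partial(Y^\circ\times D^2)\rangle$, where $Y^\circ$ is $Y$ minus an open disk. For $Y=S^j\times S^{n-1-j}$,
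$$Y^\circ\times D^2\cong(S^j\times D^{n+1-j})\,\natural\,(S^{n-1-j}\times D^{j+2}),$$
so the image is $s_js_{j+1}$. When $n=6$, Lemma 2.4 now shows that $s_2=s_4$ and $s_3$ are invertible. For $n>6$, apply the theorem inductively to $\mathcal Z(-\times S^1)$. ∎

## 3 Some Background in Surgery and Completion

From now on $n\geq6$, $q=\lfloor n/2\rfloor$ and $k=n-q-1$. Thus $k=q-1$ for $n$ even and $k=q$ for $n$ odd. For transversality and surgery in the topological category, we rely on [KS].

### 3.1 Normal Types

Let $\nu:K\to\mathbf B$ be a map, with $K$ simply connected and of finite type. A map over $\mathbf B$ includes a choice of homotopy. We write $\pi_i^\nu(K)$ for the homotopy groups of the homotopy fiber of $\nu$. They are finitely generated, and $\pi_1^\nu(K)$ has order at most $2$. The normal bordism group $\Omega_n(K)$ is $\pi_n$ of the Thom spectrum of $\nu$. It is finitely generated, and $\Omega_n(K)\otimes\mathbb Q=H_n(K;\mathbb Q)$.

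Let $B(K)$ be the Moore–Postnikov stage of $\nu$ that retains the groups $\pi_i^\nu$ with $i\leq k$. For a manifold, this is its normal $k$-type.

Let $2\leq i\leq q-1$ and $V=S^i\times D^{n-i}$. The core of $V$, with the stable framing that extends over $D^{i+1}\times D^{n-i}$, defines $\iota\in\pi_i^\nu(V)$. So an oriented embedding of $V$ in a simply connected $n$-manifold $M$ has a class $y\in\pi_i^\nu(M)$. We use the following standard facts [W2, §1].

- Every class $y$ occurs. Smooth embeddings with the same class are isotopic, since $2i+2\leq n$.
- The trace $U$ of surgery on the embedding is $M\cup_ye^{i+1}$, as a space over $\mathbf B$. Hence $\pi_i^\nu(U)=\pi_i^\nu(M)/\langle y\rangle$, and the lower groups are unchanged.
- The inclusion of the surgered manifold in $U$ is $(n-i-1)$-connected, and so is $(k+1)$-connected.
- Surgery on the standard embedding in a disk, whose class is $0$, gives $M\#(S^{i+1}\times S^{n-i-1})$.

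**Theorem 3.1** (Kreck [Kr])**.** *Let $M_0,M_1$ be simply connected closed $n$-manifolds with equal Euler characteristics. Suppose an equivalence $B(M_0)\to B(M_1)$ over $\mathbf B$ carries $[M_0]$ to $[M_1]$.*

1. *If $n$ is even, then $M_0\#^r(S^q\times S^q)\cong M_1\#^r(S^q\times S^q)$ for some $r$.*
2. *If $n$ is odd, then $M_0\cong M_1\#\Sigma$ for some $\Sigma\in bP_{n+1}$.*

*Proof.* Part (1) is [Kr, Theorem C]. We recall the argument for (2). Let $B$ be the common type. After surgery, there is a bordism $W$ over $B$ with $W\to B$ being $(q+1)$-connected. By duality, $H_*(W,M_i)$ is free and concentrated in degree $q+1$.

Elements of $G=\pi_{q+2}(B,W)=H_{q+2}(B,W)$ determine framed immersed $(q+1)$-spheres in $W$, so $G$ carries a quadratic form. Since $H_{q+1}(B,M_i)=0$, the group $G$ surjects onto both groups $H_{q+1}(W,M_i)$. These two groups are perfectly paired, so both kernels equal the radical of the intersection form on $G$. A complement to the radical is a nonsingular quadratic form.

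Take the boundary connected sum along $M_1$ with a parallelizable plumbing realizing the negative of this form. The sum of the two forms is hyperbolic, so the Whitney trick realizes it by connected summands $S^{q+1}\times S^{q+1}$. Removing them leaves an h-cobordism from $M_0$ to $M_1\#\Sigma$, where $\Sigma$ bounds the plumbing. ∎

### 3.2 Profinite Completion

For $K$ as above, $\widehat K$ is the product of the $p$-completions of $K$ [Su, MP]. The map $K\to\widehat K$ is a mod $p$ homology equivalence for all $p$, and it tensors homotopy groups with $\widehat{\mathbb Z}$.

The classifying space of oriented stable spherical fibrations has finite homotopy groups. So the universal spherical fibration over $\mathbf B$ extends uniquely to $\widehat{\mathbf B}$, and spaces over $\widehat{\mathbf B}$ have Thom spectra. The Thom spectra of $K$ and $\widehat K$ have the same completion. Therefore $\widehat\Omega_n(K)=\Omega_n(K)\otimes\widehat{\mathbb Z}$ is functorial for maps of completions over $\widehat{\mathbf B}$.

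Let $K^c$ be the homotopy pullback $\widehat K\times_{\widehat{\mathbf B}}\mathbf B$. Then $\pi_i^\nu(K^c)=\pi_i^\nu(K)\otimes\widehat{\mathbb Z}$. Maps $\widehat L\to\widehat K$ over $\widehat{\mathbf B}$ correspond to maps $L\to K^c$ over $\mathbf B$.

A **finite structure** is a simply connected space $X$ over $\mathbf B$ whose groups $\pi_i^\nu(X)$ are finite and almost all zero. It satisfies $X^c\simeq X$.

**Lemma 3.2.** *Suppose $\pi_i^\nu(K)=0$ for large $i$. There is a tower of finite structures $X_j$, with compatible maps $K\to X_j$ over $\mathbf B$, such that*
$$K^c\simeq\operatorname{holim}X_j\qquad\text{and}\qquad\widehat\Omega_n(K)\cong\lim\widehat\Omega_n(X_j)$$
*as compact groups. If $K$ is a principal $K(J,i)$-fibration over a finite structure, $i\ge 2$, we may take $X_j$ to be the associated $K(J/j!,i)$-fibration.*

*Proof.* By induction up the Moore–Postnikov tower, we arrange that
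$$\lim\pi_*^\nu(X_j)=\pi_*^\nu(K)\otimes\widehat{\mathbb Z},\qquad\operatorname{colim}H^*(X_j;T)=H^*(K;T)$$
for all finite abelian groups $T$. The first stage is already a finite structure.

Suppose $K$ is a principal $K(J,i)$-fibration over $K_0$, and $K_0$ has such a tower $X_j^0$. The cohomology condition gives
$$\operatorname{hocolim}\operatorname{Map}(X^0_j,K(T,i+1))\simeq\operatorname{Map}(K_0,K(T,i+1)).$$
After passing to a subsequence of the $X^0_j$, the reductions mod $j!$ of the $k$-invariant therefore factor through $X^0_j$, compatibly in $j$. Let $X_j$ be the resulting $K(J/j!,i)$-fibration over $X^0_j$. The condition on homotopy groups is clear. The one on cohomology follows from the Serre spectral sequence and the equality $\operatorname{colim}H^*(K(J/j!,i);T)=H^*(K(J,i);T)$.

The first condition identifies the homotopy limit. The second extends to all torsion groups $T$, since the spaces have finite type. The Atiyah–Hirzebruch spectral sequence for the cohomology theory $\operatorname{Hom}(\pi_*(-),\mathbb Q/\mathbb Z)$, applied to the Thom spectra, then gives
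$$\operatorname{colim}\operatorname{Hom}(\Omega_n(X_j),\mathbb Q/\mathbb Z)=\operatorname{Hom}(\Omega_n(K),\mathbb Q/\mathbb Z).$$
Now take Pontryagin duals. ∎

## 4 Divisible Surgeries are Invisible

For $2\leq i\leq q-1$ and $x\geq0$, let $V_x$ be the result of smooth surgery on $V=S^i\times D^{n-i}$ along the class $x\iota$.

**Definition 4.1.** An **$m$-fold $i$-surgery** on a simply connected closed $n$-manifold $M$ replaces an embedded copy of $V$ by $V_m$.

Every class in $m\pi_i^\nu(M)$ can be killed in this way. In particular, connected sum with $S^{i+1}\times S^{n-i-1}$ is an $m$-fold $i$-surgery. The next result is analogous to the congruence invariance of quantum invariants of $3$-manifolds studied by Lackenby and Gilmer (see [Gi]).

**Proposition 4.2.** *For every $n$-dimensional TQFT there is an $m_0\geq1$ with the following property. If $m_0$ divides $m$, and $M'$ is obtained from $M$ by an $m$-fold $i$-surgery, then $\langle M'\rangle=s_{i+1}\langle M\rangle$.*

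*Proof.* Fix $i$ and put $v_x=\mathcal Z(V_x)\in R=\mathcal Z(S^i\times S^{n-i-1})$. Since $V_0=V\#(S^{i+1}\times S^{n-i-1})$, it suffices to show that $v_0,v_1,v_2,\dots$ is periodic from the start.

*The sequence takes finitely many values.* The space $R$ is a finite-dimensional commutative algebra, whose product inserts two fillings into parallel copies of $V$ inside $V$. The element $v_0$ is the image of $s_{i+1}$ under the algebra map $\mathcal Z(S^{n-1})\to R$ given by puncturing $V$. So it is invertible by Theorem 2.1.

The square $v_x^2$ is represented by surgery on two disjoint spheres of class $x\iota$. After the first surgery, the second sphere has class zero. Hence $v_x^2=v_0v_x$, and $v_x/v_0$ is one of the finitely many idempotents of $R$.

*The sequence satisfies a reversible recurrence.* Let $\iota_1,\iota_2$ be the classes of the two cores of $V\natural V$. Choose embeddings
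$$\theta:V\natural V\to\operatorname{Int}(V\natural V),\quad(\iota_1,\iota_2)\mapsto(\iota_1+\iota_2,\iota_2),$$
$$\rho:V\natural V\to\operatorname{Int}V,\quad(\iota_1,\iota_2)\mapsto(0,\iota).$$
Each is obtained by embedding two copies of $V$ disjointly and joining them by a tube. Let $t$ and $P$ be the values of $\mathcal Z$ on their complements. The map $\theta$ is a homotopy equivalence with simply connected complement. So this complement is an h-cobordism, hence a product, and $t$ is invertible.

If $w$ is the value of $\mathcal Z$ on $V\natural V$ surgered along $\iota_1$, then $v_x=Pt^xw$. Thus $v_x$ satisfies the recurrence given by the characteristic polynomial of $t$, whose constant term is nonzero. If its degree is $d$, any $d$ consecutive terms determine all earlier and later terms. Some block of $d$ terms occurs twice, so the sequence is periodic. ∎

## 5 Surgery on Manifolds of the Same Genus

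**Theorem 5.1.** *Let $M$ and $N$ have the same genus, and let $m\geq1$. There are manifolds $M'$ and $N'$, obtained from $M$ and $N$ by equal numbers of $m$-fold $i$-surgeries for each $i\in\{2,\dots,q-1\}$, such that $M'\cong N'\#\Sigma$ for some $\Sigma\in bP_{n+1}$. If $n$ is even, then $\Sigma=S^n$.*

### 5.1 Surgery Below the Middle Dimension

Call $M$ and $N$ **matched** if their Euler characteristics agree and there is an equivalence $h:\widehat{B(M)}\to\widehat{B(N)}$ over $\widehat{\mathbf B}$ with $h_*[M]=[N]$. Manifolds of the same genus are matched, because completion commutes with Moore–Postnikov truncation and preserves mod $p$ Betti numbers.

**Lemma 5.2.** *Let $M$ and $N$ be matched and $2\leq i\leq q-1$. After equal numbers of suitable $m$-fold $i$-surgeries, they are still matched, their groups $\pi_i^\nu$ are finite, and their lower groups are unchanged.*

*Proof.* Choose surjections $a:\mathbb Z^r\to m\pi_i^\nu(M)$ and $a':\mathbb Z^r\to m\pi_i^\nu(N)$ with the same $r$. Two surjections from $\mathbb Z_p^r$ to the same $\mathbb Z_p$-module differ by an automorphism. So $h_*\widehat a=\widehat a'\gamma$ for some $\gamma\in GL_r(\widehat{\mathbb Z})$.

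Attach $r$ cells of dimension $i+1$ to $B(M)$ along $a$, and to $B(N)$ along $a'$, obtaining spaces $C$ and $C'$ over $\mathbf B$. The matrix $\gamma$ is realized by a self-equivalence of the completion of $\bigvee^rS^i$. Thus the pushout diagrams defining $C$ and $C'$ become equivalent over $\widehat{\mathbf B}$ after completion. Homotopy pushouts preserve mod $p$ homology equivalences, so $h$ extends to an equivalence $\widehat C\to\widehat{C'}$ over $\widehat{\mathbf B}$.

Now perform the $r$ $m$-fold surgeries prescribed by $a$, obtaining $M'$ and a trace $U$. The maps $M'\to U\to C$ are $(k+1)$-connected. Hence $B(M')\simeq B(C)$, and $U$ shows that $[M']$ is the image of $[M]$. The same holds for $N'$ and $C'$. The Euler characteristics change equally, so $M'$ and $N'$ are matched. Finally, $\pi_i^\nu(M')=\pi_i^\nu(M)/m$, and likewise for $N'$. ∎

Apply the lemma for $i=2,\dots,q-1$ in turn. We may then assume that $M$ and $N$ are matched and that their groups $\pi_i^\nu$ are finite for $i<q$.

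If $n$ is even, $B(M)$ and $B(N)$ are now finite structures. So $h$ comes from an equivalence $B(M)\to B(N)$ over $\mathbf B$. This carries $[M]$ to $[N]$, because $\Omega_n$ injects into $\widehat\Omega_n$. Theorem 3.1(1) then proves Theorem 5.1 for even $n$.

### 5.2 The Middle Dimension for Odd $n$

Let $n=2q+1$, and write
$$B=B(M),\quad B'=B(N),\quad u=[M],\quad u'=[N],\quad H=\pi_q^\nu(B),\quad H'=\pi_q^\nu(B').$$
The preceding Moore–Postnikov stages of $B$ and $B'$ are finite structures. We use $h$ to identify them with one space $X$. Then $B$ and $B'$ are principal fibrations over $X$ with fibers $K(H,q)$ and $K(H',q)$, and $h$ gives a map $B\to(B')^c$ over $X$.

The groups $H$ and $H'$ may be infinite, so $h$ need not come from an integral equivalence. We correct it after stabilization, in the spirit of the non-cancellation examples of Hilton and Roitberg [HR].

**Proposition 5.3.** *For some $r$, there is an equivalence $B\times K(\mathbb Z^r,q)\to B'\times K(\mathbb Z^r,q)$ over $X$ carrying $(\mathrm{id},0)_*u$ to $(\mathrm{id},0)_*u'$.*

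We need two lemmas. Let $E\to X$ be a principal $K(J,q)$-fibration with $J$ finitely generated, let $g_0:B\to E$ be a map over $X$, and put $D=H^q(B;J)$. Using the principal action, the maps $B\to E$ over $X$ are the $g_0+d$ with $d\in D$. The maps $B\to E^c$ over $X$ are the $g_0+d$ with $d\in H^q(B;\widehat J)=\widehat D$.

**Lemma 5.4.** *The map $\beta:\widehat D\to\widehat\Omega_n(E)$, $\beta(d)=(g_0+d)_*u$, is continuous. For $d\in D$, the rational class of $\beta(d)-\beta(0)$ is a linear function of $d\frown u\in H_{q+1}(B;J\otimes\mathbb Q)$.*

*Proof.* Let $E_j$ be the associated $K(J/j!,q)$-fibration. The image of $\beta(d)$ in $\widehat\Omega_n(E_j)$ depends only on $d$ mod $j!$. Continuity follows from Lemma 3.2.

For $d\in D$, the map $g_0+d$ is $(\mathrm{id},d):B\to B\times K(J,q)$ followed by a map independent of $d$. The rational homology of $K(J,q)$ lies in degrees divisible by $q$, and $3q>n$. So $(\mathrm{id},d)_*u$ has at most three rational Künneth components. The first is $u$, the second is $\pm d\frown u$, and the third vanishes because $H_1(B)=0$. ∎

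Call a map $g:B\to B'$ over $X$ **admissible** if $g_*u=u'$.

**Lemma 5.5.** *For every $e\geq1$, there is an admissible $g$ such that $g_*:H\to H'$ is an isomorphism at each prime dividing $e$.*

*Proof.* The obstruction to a map $B\to B'$ over $X$ lies in $H^{q+1}(B;H')$. It vanishes in the completion of this group, because $h$ exists. So it vanishes, and we may choose a map $g_0$. Take $E=B'$ in Lemma 5.4 and write $h=g_0+\delta$ with $\delta\in\widehat D$.

Modulo torsion, $\beta$ is an affine map on $D$. By continuity, it is given on $\widehat D$ by the completion of that affine map. So the equation $\beta(d)=u'$ modulo torsion is an integral system of linear equations with the solution $\delta$ over $\widehat{\mathbb Z}$. Completion is exact and faithful on finitely generated abelian groups, so $\delta$ is a limit of solutions $d\in D$.

For these solutions, $\beta(d)-u'$ lies in the finite torsion subgroup of $\Omega_n(B')$ and tends to zero. Hence $g=g_0+d$ is admissible once $d$ is close enough to $\delta$. We may also assume $d\equiv\delta$ mod $e$, so that $g_*\equiv h_*$ mod $e$ on $H$. For $p\mid e$, Nakayama's lemma makes $g_*\otimes\mathbb Z_p$ a surjection between isomorphic finitely generated modules. It is therefore an isomorphism. ∎

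*Proof of Proposition 5.3.* Since $X$ is simply connected, the Serre spectral sequence gives an exact sequence
$$0\to H_{q+1}(B;\mathbb Q)\to H_{q+1}(X;\mathbb Q)\to H\otimes\mathbb Q\to H_q(B;\mathbb Q)\to H_q(X;\mathbb Q).$$
Put
$$P=\{c\frown u: c\in H^{q+1}(X;\mathbb Q)\}\subset H_q(B;\mathbb Q).$$
The space $X$ has the rational cohomology of $\mathbf B$, which lies in even degrees. So either $P=0$ or $H_q(X;\mathbb Q)=0$. In both cases, $P$ lies in the image of $H\otimes\mathbb Q$.

Define a filtration $T\subset L_0\subset L_1\subset H$. Here $T$ is the torsion subgroup, and $L_0$ and $L_1$ are the preimages of $0$ and $P$ under $H\to H_q(B;\mathbb Q)$. The quotients $L_0/T$, $L_1/L_0$ and $F=H/L_1$ are free. Define $T',L_0',L_1',F'$ in the same way for $B'$.

*Step 1: the lower quotients.* The space $L_0\otimes\mathbb Q$ is the image of $H_{q+1}(X;\mathbb Q)$, and $(L_1/L_0)\otimes\mathbb Q=P$. An admissible $g$ is a map over $X$ and satisfies $g_*(c\frown u)=c\frown u'$. So it preserves the filtrations, and the induced maps
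$$L_0/T\to L_0'/T',\qquad L_1/L_0\to L_1'/L_0'\tag{5.1}$$
are rationally surjective and independent of $g$.

Suppose $g_*:H\to H'$ is an isomorphism at $p$. Then it is a rational isomorphism carrying $L_i\otimes\mathbb Q$ onto $L_i'\otimes\mathbb Q$. The subgroups in the filtrations are saturated, so $g$ is an isomorphism at $p$ on every graded piece. Lemma 5.5 supplies such a $g$ for each $p$. Hence the two maps (5.1) are isomorphisms.

*Step 2: a cohomology class detecting $F$.* Let $\mathrm{pr}:H\to F$ be the projection. Its rationalization factors through a linear map $H_q(B;\mathbb Q)/P\to F\otimes\mathbb Q$. Clearing denominators gives $b\in H^q(B;F)$ which vanishes on $P$ and restricts to $e\cdot\mathrm{pr}$ on $H$, for some $e\geq1$.

The map $H^{q+1}(X;\mathbb Q)\to H^{q+1}(B;\mathbb Q)$ is onto, so $b\frown u=0$ rationally. Apply Lemma 5.4 with $E=B\times K(F,q)$ and $g_0=(\mathrm{id},0)$. It shows that $(\mathrm{id},j!\,b)_*u-(\mathrm{id},0)_*u$ is torsion for all $j$ and tends to zero. After replacing $b$ and $e$ by a multiple, we have
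$$(\mathrm{id},b)_*u=(\mathrm{id},0)_*u.\tag{5.2}$$

*Step 3: the equivalence.* Choose an admissible $g$ that is an isomorphism on $H$ at the primes dividing $e|T|$. Since $T\cong T'$ abstractly, $g$ maps $T$ isomorphically to $T'$. By Step 1, it maps $L_1$ isomorphically to $L_1'$. The induced map $\bar g:F\to F'$ is injective modulo every prime dividing $e$.

It follows that $(\bar g,e):F\to F'\oplus F$ is injective modulo every prime. So
$$(g_*,\,e\cdot\mathrm{pr}):H\to H'\oplus F$$
is injective, with free cokernel of rank $r=\operatorname{rank}F'=\operatorname{rank}F$. Let $\kappa:\mathbb Z^r\to H'\oplus F$ be the inclusion of a complement. Using the principal action of $K(H'\oplus F,q)$, define
$$\Phi:B\times K(\mathbb Z^r,q)\to B'\times K(F,q),\qquad\Phi(x,y)=(g(x),b(x))+\kappa(y).$$
This map over $X$ is an equivalence on fibers, and hence an equivalence. By (5.2),
$$\Phi_*(\mathrm{id},0)_*u=(g\times\mathrm{id})_*(\mathrm{id},b)_*u=(g\times\mathrm{id})_*(\mathrm{id},0)_*u=(\mathrm{id},0)_*u'.\qquad∎$$

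*Proof of Theorem 5.1 for odd $n$.* Surgery on $r$ trivial $(q-1)$-spheres turns $M$ into $M\#^r(S^q\times S^{q+1})$. The trace is $M\vee\bigvee^rS^q$, with trivial normal bundle on the spheres. So the new manifold has normal $q$-type $B\times K(\mathbb Z^r,q)$ and bordism class $(\mathrm{id},0)_*u$. The same holds for $N$. Now apply Proposition 5.3 and Theorem 3.1(2). ∎

## 6 Finite Gauge Theories Detect the Genus

For a finite structure $X$, let $[M,X]$ be the finite set of homotopy classes of maps $M\to X$ over $\mathbf B$.

**Proposition 6.1.** *For every finite structure $X$ and every character $\omega:\Omega_n(X)\to U(1)$, there is an ordinary TQFT with*
$$\mathcal Z_{X,\omega}(M)=\sum_{f\in[M,X]}w(f)\,\omega(f_*[M])$$
*on closed $n$-manifolds. The weights $w(f)$ are positive and independent of $\omega$.*

*Proof.* These are the finite path integral theories of [RS], which generalize those of Dijkgraaf–Witten, Freed and Quinn. They are constructed there as super TQFTs. We recall the construction in order to check the additional claims.

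Closed $(n-1)$-manifolds over $X$, together with bordisms over $X$ modulo bordism relative to the boundary, form a Picard groupoid with $\operatorname{Aut}(\varnothing)=\Omega_n(X)$. The character $\omega$ extends to a symmetric monoidal functor $\mathcal L$ from this groupoid to Hermitian super lines. The state space of $Y$ consists of the parallel sections of $\mathcal L$ over the $\pi$-finite space $\operatorname{Map}_{\mathbf B}(Y,X)$. A bordism acts by summing $\mathcal L$ over its maps to $X$, weighted by homotopy cardinality. In particular,
$$w(f)=\prod_{i\geq1}|\pi_i(\operatorname{Map}_{\mathbf B}(M,X),f)|^{(-1)^i}.$$
Functoriality uses only that $\operatorname{Map}_{\mathbf B}(-,X)$ turns gluings into homotopy pullbacks of $\pi$-finite spaces [RS, §§2, 4]. This holds in both categories.

The state spaces are purely even. Indeed, suppose a parallel section is nonzero at $g:Y\to X$. Then every loop at $g$ acts trivially on $\mathcal L(Y,g)$. Each extension of $g$ to $Y\times S^1$ comes from such a loop, so $\omega$ takes on it the value $\operatorname{sdim}\mathcal L(Y,g)$. One of these extensions bounds, since $g$ extends over $Y\times D^2$. Thus the superdimension is $1$.

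Finally, give the state spaces the inner products defined by homotopy cardinality. Reversing a bordism inverts it in the Picard groupoid and reverses its span of mapping spaces, so it gives the adjoint operator. The theory is therefore unitary, and unitary TQFTs are ordinary [No, §1.3]. ∎

**Proposition 6.2.** *If every $\mathcal Z_{X,\omega}$ agrees on the simply connected closed $n$-manifolds $M$ and $N$, then they have the same genus.*

*Proof.* For each $X$, the hypothesis says that two finitely supported positive measures on $\Omega_n(X)$ have the same Fourier transform. They therefore have the same support:
$$\{f_*[M]:f\in[M,X]\}=\{g_*[N]:g\in[N,X]\}.$$

Let $K$ be the Moore–Postnikov stage of $M\to\mathbf B$ retaining $\pi_i^\nu$ for $i\leq n+1$. Then $\Omega_n(M)=\Omega_n(K)$. Let $X_j$ be the tower of Lemma 3.2, with maps $f_j:M\to X_j$. The sets
$$\{g\in[N,X_j]:g_*[N]=(f_j)_*[M]\}$$
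are finite and nonempty, so their inverse limit is nonempty. An element of it gives a map $N\to\operatorname{holim}X_j\simeq K^c$, which lifts to $M^c$ because $\dim N=n$. We obtain $h:\widehat N\to\widehat M$ over $\widehat{\mathbf B}$. By Lemma 3.2, $h_*[N]=[M]$.

In particular, $h$ preserves mod $p$ fundamental classes. By Poincaré duality, $h^*$ is injective on mod $p$ cohomology. Exchanging $M$ and $N$ shows that their mod $p$ Betti numbers agree. So $h^*$ is an isomorphism for every $p$, and $h$ is an equivalence. ∎

*Proof of Theorem A.* Clearly (1) implies (2). Propositions 6.1 and 6.2 show that (2) implies (3).

Assume (3), and let $\mathcal Z$ be a TQFT. Apply Theorem 5.1 with $m$ as in Proposition 4.2. We obtain $s\langle M\rangle=s\langle N\#\Sigma\rangle$, where $s$ is a product of powers of $s_3,\dots,s_q$. By Theorem 2.1, we may cancel $s$, so
$$\mathcal Z(M)=\mathcal Z(N\#\Sigma).$$
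If $n$ is even or the category is topological, then $\Sigma\cong S^n$. If $n\equiv3\pmod4$, Theorem 1.2 removes $\Sigma$. This proves (1) in these cases.

In the remaining case, $\Sigma$ is $S^n$ or $\Sigma_K$ [KM]. Suppose one TQFT distinguished $M$ from $N$ and another distinguished $M$ from $N\#\Sigma_K$. Choosing one $m$ that works for both would give a contradiction. Conversely, $N\#\Sigma_K$ has the same genus as $N$, because the collapse map $N\#\Sigma_K\to N$ is a homotopy equivalence normally bordant to the identity. ∎

## 7 Finiteness and Counter-Examples

We use the following theorem of Wilkerson ([Wi]; see also [MP, Chapter 13]). If $E$ is simply connected, of finite type, and has finitely many nonzero homotopy groups, then only finitely many simply connected homotopy types of finite type have the same $p$-completions as $E$ for all $p$.

*Proof of Theorem B.* By Theorem A, it suffices to show that a genus is finite. Choose classes $p_i\in H^{4i}(\mathbf B;\mathbb Z)$, $1\leq i\leq n/4$, that are rationally nonzero multiples of the Pontryagin classes. For a simply connected closed $n$-manifold $N$ with $n$th Postnikov section $P_nN$, let $E(N)$ be the homotopy fiber of
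$$P_nN\times\prod_iK(\mathbb Z,2ni)\longrightarrow\prod_iK(\mathbb Z,2ni+4i).$$
The $i$th component of this map is $p_i(N)\times z_i$, where $z_i$ is the fundamental class of $K(\mathbb Z,2ni)$. The completion of $E(N)$ depends only on the genus of $N$. By Wilkerson's theorem, $E(N)$ takes finitely many homotopy types as $N$ ranges over a genus.

An equivalence $E(N)\simeq E(N')$ induces $P_nN\simeq P_nN'$, and hence a homotopy equivalence $N\simeq N'$. The $2ni$th Postnikov section of $E(N)$ is the product of the preceding section with $K(\mathbb Z,2ni)$, and the next $k$-invariant is $p_i(N)\times z_i$. The equivalence preserves this invariant up to sign. It preserves $z_i$ up to sign and addition of a class from the preceding section. So it preserves $p_i$ up to sign.

A genus therefore contains only finitely many possibilities for the homotopy type together with the rational Pontryagin classes. By the simply connected surgery exact sequence, each is realized by finitely many manifolds. ∎

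*Proof of Theorem C.* The construction is a variant of Novey's, in which the signature of the form is also allowed to change. For an even unimodular form $Q$ of rank $8l$, let $P_Q=(\bigvee^{8l}S^2)\cup e^4$ be the Poincaré complex with intersection form $Q$. Let $P_0=\#^{4l}(S^2\times S^2)$, with a stable framing. We give all these spaces the trivial map to $\mathbf B$.

The form $Q$ has determinant $1$, so it is hyperbolic over every $\mathbb Z_p$. Hence there is an equivalence $\widehat{P_0}\to\widehat{P_Q}$ of degree one. It carries $[P_0]$ to a degree one class $\alpha\in\widehat\Omega_4(P_Q)$. The degree map $\Omega_4(P_Q)\to\mathbb Z$ has finite kernel, so $\alpha$ is integral. Represent $\alpha$ by a map $W\to P_Q$ from a stably framed closed smooth $4$-manifold.

The normal map $W\times S^{n-4}\to P_Q\times S^{n-4}$ bounds $W\times D^{n-3}\to P_Q\times D^{n-3}$. Both targets are simply connected. By the $\pi$-$\pi$ theorem [W2, Theorem 3.3], the first map is normally bordant to a homotopy equivalence
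$$M_Q\to P_Q\times S^{n-4},$$
with $M_Q$ smooth. By construction, $M_Q$ has the same genus as $P_0\times S^{n-4}$. After adding $\Sigma_K$ to $M_Q$ if necessary, Theorem A shows that the two are indistinguishable. They are then also indistinguishable by topological TQFTs.

Products of degree two classes in $M_Q$ recover $Q$, up to sign over $\mathbb Z$ and up to a scalar over $\mathbb R$. For $n>6$, use the cup square. For $n=6$, the cubic form on $H^2$ is $3tQ(x)$, and $Q$ is its irreducible quadratic factor. Connected sums with $S^q\times S^q$ do not affect these products.

Thus $M_{E_8}$ and $\big(\#^4(S^2\times S^2)\big)\times S^{n-4}$ are indistinguishable, but have non-isomorphic real cohomology rings. For large families, take $Q=E_8^{\oplus2j}\oplus E_{16}^{\oplus(r-j)}$ with $0\leq j\leq r$. These $r+1$ forms are pairwise non-isometric, since a positive definite lattice decomposes uniquely into indecomposable ones. ∎
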